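\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lap}{\lessapprox}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\fa}{{\mathfrak a}}

\title[Failure of scattering below the quintic power]
{Failure of scattering for NLS on $\R$ and $\R\times\T$ in the energy space below the quintic power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
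We show that for every power strictly between cubic and quintic the defocusing NLS on $\R$ has arbitrarily small $H^1$ solutions which do not scatter. Hence the quintic power is the exact threshold for $H^1$ scattering on $\R$ and on $\R\times\T$.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{TV} Tzvetkov and Visciglia proved that all finite energy solutions to the defocusing NLS on $\R^d\times\T$, with nonlinearity $u|u|^\alpha$, scatter when $4/d<\alpha<4/(d-1)$. They observed that going below $4/d$ would require an $H^1$ scattering theory for the $L^2$-subcritical equation on $\R^d$. Whether such a theory exists is a classical question, and there is good evidence in its favour. For $2/d<\alpha<4/d$ the nonlinearity is short range, there are no solitary waves, the potential energy of every $H^1$ solution tends to zero (see \cite{Vis}), and every $H^1$ solution with finite variance scatters (see \cite{TY}, \cite{BGTV}).

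Our aim is to answer this question, in the negative and for all powers, when $d=1$. We consider the Cauchy problems
\begin{equation}\label{NLS}
\begin{cases}
i\partial_t u+\frac12\partial_x^2u=u|u|^\alpha,\quad (t,x)\in\R\times\R,\\
u(0,x)=f(x)\in H^1(\R),
\end{cases}
\end{equation}
which are globally well-posed (see \cite{Caz}). The main result provides solutions whose mass spreads more slowly than that of any free wave.

\begin{thm}\label{main}
Let $2<\alpha<4$, $2/\alpha<\beta<1$ and $0<\eta_0<1$. Then there exists $f\in H^1(\R)$ with $0<\|f\|_{H^1}<\eta_0$ such that the solution to \eqref{NLS} satisfies
\begin{equation}\label{loc}
\liminf_{t\to+\infty}\int_{|x|\le t^\beta}|u(t,x)|^2dx\ge(1-\eta_0)\|f\|_{L^2}^2 .
\end{equation}
In particular, for every $f_+\in L^2(\R)$,
$$\liminf_{t\to+\infty}\|u(t)-e^{it\partial_x^2/2}f_+\|_{L^2}^2\ge(1-\eta_0)\|f\|_{L^2}^2 .$$
\end{thm}

Together with known results, this settles for which powers there is asymptotic completeness in the energy space.

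\begin{thm}\label{threshold}
Let $\alpha>0$ and consider $i\partial_tu+\frac12\Delta u=u|u|^\alpha$ on $\R$ or on $\R\times\T$. Then the following are equivalent:
\begin{enumerate}
\item every $H^1$ solution scatters in $H^1$;
\item every solution which is small enough in $H^1$ scatters in $L^2$;
\item $\alpha\ge4$.
\end{enumerate}
\end{thm}

\begin{remark}
The positive results in the short range $L^2$-subcritical regime assume either a weight or a randomization of the data (see \cite{TY}, \cite{BGTV}, \cite{SW}, \cite{BT}). Theorem~\ref{main} shows that on the line some assumption of this kind is necessary.
\end{remark}

\begin{remark}
The closest negative results that we know are the following. Soffer \cite{So} constructs sublinearly spreading solutions for a saturated \emph{focusing} equation in dimension $d\geq2$, by using the mass critical ground state. Chen \cite{Ch} shows, by inverse scattering, that small and very distant perturbations can destroy the usual phase correction for the long range cubic equation. We also use small and distant perturbations, but here they change the location of almost all the mass.
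\end{remark}

\begin{remark}
We do not treat $d\ge2$. The proof needs the nonlinearity to be $C^3$. It also needs an approximate solution of accuracy better than $\ep^{d/4}$, where $\ep$ is the semiclassical parameter, and ours has accuracy about $\ep^{3/11}$.
\end{remark}

Theorem~\ref{main} follows from the next proposition by compactness, as in \cite{Me}.

\begin{prop}\label{key}
Let $\alpha,\beta,\eta_0$ be as in Theorem~\ref{main}. There exists $\tau>0$ such that for every $\tau'>\tau$ there is a solution $u$ to the equation in \eqref{NLS} with $\sup_t\|u(t)\|_{H^1}\le2$, $\|u\|_{L^2}^2\le1+\eta_0$ and
$$\int_{|x|\le|t|^\beta}|u(t,x)|^2dx\ge1-\eta_0,\qquad -\tau'\le t\le-\tau .$$
\end{prop}

Let us describe the proof. Most of the mass is carried by one WKB beam, which we call the core. At times $-\tau_k$ it collides with finitely many auxiliary beams of total mass $O(k^{-2})$. A resonance of high order moves almost all its mass to a new beam whose rays converge faster. Read backwards in time, each collision stops the expansion of the core. One of the auxiliary beams is a short grating, which switches the resonance on and off and steers it. The size of the core stays below $|t|^{2/\alpha}$, which is $o(|t|)$ since $\alpha>2$. It also stays much larger than $|t|^{1/2}$ since $\alpha<4$, and this is why geometric optics applies.

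The main difficulty is that between two collisions errors on the core are amplified by a power of $\tau_k$, and for $\alpha$ close to $4$ the product of these losses is too large. We show that the new core inherits only a \emph{smooth} part of the amplified error. This part is absorbed in the approximate solution, by adjusting the beams of the later collisions.

\begin{remark}
For resonant multiphase geometric optics we quote \cite{JMR} and \cite{CDS}, and for the design of frequency sets producing a prescribed transfer we quote \cite{Iteam}. The grating is a version of quasi-phase matching in nonlinear optics (see \cite{ABDP}), and the smoothing of the errors is similar to what is called beam cleanup in Raman amplifiers. The Wiener algebra approach of \cite{CDS} is not available for our non-smooth nonlinearity. We replace it by an average over the velocities of the beams.
\end{remark}

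\section{Some Useful Linear Estimates}
From now on $\alpha,\beta$ are fixed. We set $p=\alpha+2$ and $F(z)=|z|^\alpha z$. Then $F\in C^3$, and $F'$ denotes its real differential. The number $\delta>0$ will be small depending on $\alpha,\beta$, and
$$\gamma=\tfrac2\alpha(1-\delta),\qquad g=\big(\tfrac4\alpha-1\big)(1-\delta),\qquad \tau_k=\exp\big((1+\tfrac\delta{10})^k\big).$$
We only consider $k\geq k_0$, with $k_0$ large depending on $\delta$ and $\eta_0$. The $k$-th collision is described in rescaled variables, where the equation reads
$$L_\ep u=F(u),\qquad L_\ep=i\partial_t+\tfrac\ep2\partial_x^2 .$$
It involves the following parameters, whose index $k$ is usually omitted:
\begin{equation}\label{param}
n=k^2,\quad \Lambda=\tau_k^\delta,\quad b\sim\Lambda^{-1},\quad \ep=\tau_k^{-g+o(1)},\quad h=\ep^{1/3}.
\end{equation}
Constants in $\lesssim$ and $O(\cdot)$ may depend on $\alpha,\delta$. We write $n^*$ for a power of $n$ whose exponent may depend on $\alpha,\delta$, and $E$ for a quantity $\exp(n^*)$. Thus $E=\tau_k^{o(1)}$. We write $Y\lap Y'$ if $Y\le\Lambda^CY'$ with $C$ \emph{depending only on $\alpha$}. Such a loss is absorbed by any power of $\ep$ which is independent of $\delta$.

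The collision takes place for $|t|\le T_*$, where $T_*=n^*$. On this interval we set
$$\|w\|_{\cS}=\|w\|_{L^\infty_tL^2_x}+\ep^{1/4}\|w\|_{L^4_tL^\infty_x},\qquad
\|f\|_{\cN}=\Big\|\int_{-T_*}^te^{i(t-s)\ep\partial_x^2/2}f(s)ds\Big\|_{\cS}.$$
Free waves satisfy the Strichartz estimate $\|w\|_\cS\lesssim\|w(0)\|_{L^2}$ (see \cite{Caz}). Hence $\|f\|_\cN\lesssim\|f\|_{L^1_tL^2_x}$, and multiplication by the indicator of a time interval is bounded on $\cN$. We also use the Hilbert norm
$$[f]^2=\sum_{I}\Big\|\int_Ie^{-it\ep\partial_x^2/2}f(t)dt\Big\|_{L^2}^2+\ep\|f\|_{L^2_{t,x}}^2,$$
where $I$ runs over the dyadic subintervals of $[-T_*,T_*]$ of length at least $\ep$. We have
\begin{equation}\label{RM}
\|f\|_\cN\lesssim|\log\ep|\,[f].
\end{equation}
This is the Rademacher--Menshov argument. We split $[-T_*,t]$ into at most one dyadic interval of each generation and a piece of a smallest one. Each generation contributes a piecewise free wave whose data are square summable.

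The next lemma is a quantitative form of the estimate of H\"ormander \cite{Ho}.

\begin{lem}\label{hor}
Let $d\in\{1,2\}$, let $\mathcal Q\subset\R^d$ be a cube of side $\lambda$, let $\mathcal W\subset\R^d$ be convex and let $M$ be an invertible matrix. Assume that the real phase $\Psi(z,w)$ satisfies on $2\mathcal Q\times\mathcal W$
$$|(\partial_z\partial_w\Psi-M)M^{-1}|\le\tfrac12,\qquad|(\partial_z^j\partial_w\Psi)M^{-1}|\le\lambda^{1-j},\quad 2\le j\le4 .$$
Then $\|\int_{\mathcal Q}e^{i\Psi/\ep}G(z)dz\|^2_{L^2(\mathcal W)}\lesssim\ep^d|\det M|^{-1}\|G\|_{L^2}^2$ for every $\ep>0$.
\end{lem}
\begin{proof}
We insert a smooth cut-off adapted to $\mathcal Q$ and compose the operator with its adjoint. After three integrations by parts the kernel is $O(\lambda^d(1+\lambda|M(w-w')|/\ep)^{-3})$, and we conclude by the Schur test.
\end{proof}

Next we introduce beams. A real function $\psi$ defines the rays $x=y+t\psi'(y)$, with \emph{label} $y$ and Jacobian $J=1+t\psi''(y)$. As long as $J>0$, the phase $\phi(t,x)=\psi(y)+\frac t2\psi'(y)^2$ solves $\phi_t+\frac12\phi_x^2=0$, and
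\begin{equation}\label{ray}
L_\ep\big(e^{i\phi/\ep}J^{-1/2}z(t,y)\big)=e^{i\phi/\ep}J^{-1/2}\big(i\partial_tz+\ep\Delta_Jz+\ep q_Jz\big).
\end{equation}
Here $\Delta_J=\frac12\partial_yJ^{-2}\partial_y$, and $q_J=O(J^{-3}|J_{yy}|+J^{-4}J_y^2)$ is real. A \emph{beam} is a function $e^{i\phi/\ep}a$ with \emph{amplitude} $a=J^{-1/2}\tilde a(t,y)$, and $\tilde a$ is its \emph{profile}. The beam is \emph{free} if $i\partial_t\tilde a=J^{-\alpha/2}F(\tilde a)$. We write
\begin{equation}\label{VW}
J^{-\alpha/2}F'(\tilde a)z=V_1z+V_2\bar z,\qquad V_1=(1+\tfrac\alpha2)|a|^\alpha,\quad V_2=\tfrac\alpha2|a|^{\alpha-2}a^2 .
\end{equation}
Finally $\|z\|_{H^s_\ep}=\|(1-\ep\partial_y^2)^{s/2}z\|_{L^2}$ and $\|z\|_\cZ=\|z\|_{L^\infty_tH^1_\ep}+\|\partial_tz\|_{L^\infty_tH^{-1}_\ep}$.

\begin{lem}\label{flight}
Consider a free beam on a time interval of length $\lap1$, starting at $t_0$. Assume that $J$, $J^{-1}$ and the $y$-derivatives of $J$ are $\lap1$, that $\exp\int\|J_t/J\|_{L^\infty}dt\lap1$, and that $|\partial_y^j\tilde a|\lap h^{-j}$ for $j\le2$.
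\begin{enumerate}
\item If $i\partial_tz+\ep\Delta_Jz=V_1z+V_2\bar z+f$, then $\|z\|_\cZ\lap\|z(t_0)\|_{H^1_\ep}+\|f\|_{L^\infty_tH^1_\ep}$.
\item Let $\Pi$ be a smooth even cut-off to frequencies $\lesssim R\ep^{-1/2}$, with $R\ge1$. If $i\partial_tz+\ep\Delta_Jz=f$, then
$$\Big|\iint\bar V_2\,z\,(1-\Pi)z\,dydt\Big|\lap(R^{-2}+\ep^{1/6})\big(\|z\|_{L^\infty_tL^2_y}+\|f\|_{L^1_tL^2_y}\big)^2 .$$
\end{enumerate}
\end{lem}
\begin{proof}
For (1) we write the equation as $i\partial_tz=\mathcal Lz+|a|^\alpha z+f$, where $\mathcal L$ is the real linear operator associated with the nonnegative form
$$\mathcal E=\int\tfrac\ep2J^{-2}|z_y|^2+\alpha J^{-\alpha/2}|\tilde a|^{\alpha-2}({\rm Re}\,\bar{\tilde a}z)^2\,dy .$$
The term $|a|^\alpha z$ rotates $z$ at the same speed as $\tilde a$, so it does not change ${\rm Re}\,\bar{\tilde a}z$. Its effect on the first part of $\mathcal E$ is $\lap\ep h^{-1}\|z\|_{L^2}\|z_y\|_{L^2}$. Hence
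\begin{align*}
\mathcal E'&\le C\|J_t/J\|_{L^\infty}\mathcal E+\Lambda^C\big(\ep^{1/6}\|z\|_{H^1_\ep}^2+\|z\|_{H^1_\ep}\|f\|_{H^1_\ep}\big),\\
\tfrac d{dt}\|z\|_{L^2}&\lap\mathcal E^{1/2}+\|f\|_{L^2},
\end{align*}
with $C=C(\alpha)$. We integrate the first inequality, then the second, and absorb the term with $\ep^{1/6}$.

For (2) let $\mathcal G=(1-\Pi)(-\ep\partial_y^2)^{-1}$. On $L^2$ we have $\|\mathcal G\|\lesssim R^{-2}$, $\|\ep\partial_y\mathcal G\|\lesssim\ep^{1/2}$ and $\|[\Pi,J^{-2}]\|\lap\ep^{1/2}$. Therefore the operators $\ep\Delta_J\bar V_2J^2\mathcal G$ and $\bar V_2J^2\mathcal G\ep\Delta_J$ both equal $-\frac12\bar V_2(1-\Pi)$, up to an error $\lap\ep^{1/6}$. This gives
$$\frac d{dt}\int\bar V_2J^2z\,\mathcal Gz\,dy=-i\int\bar V_2z(1-\Pi)z\,dy$$
up to an error $\lap(R^{-2}+\ep^{1/6})\|z\|_{L^2}(\|z\|_{L^2}+\|f\|_{L^2})$. We conclude by integrating in time.
\end{proof}

\section{Fixing the velocities and the phases of a collision}\label{phases}
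The beams of a collision are indexed by
$$\mathcal I=\{A,B,S,O,D,G,P,Q\}\cup\cB_1\cup\cB_2 .$$
Here $A$ and $B$ are the old and the new core, and $S$ is the grating. The beam $O$ carries away the change of curvature. The beams $D,G$ delimit the region where the transfer occurs, and $P,Q$ adjust the phase of $A$. The two \emph{blocks} $\cB_1,\cB_2$ close the resonances.

Let $N_0\geq 10^5$ be an integer such that $\delta N_0>3g$, so that $b^{N_0}\le\ep^3$. We fix blocks with more than $N_0$ elements each, signs $\nu_j=\pm1$, and distinct numbers $\bar v_j\in(\frac14,\frac34)$, such that
$$\sum_{\cB_1}\nu_j(1,\bar v_j,\bar v_j^2)=(1,1,1),\qquad\sum_{\cB_2}\nu_j(1,\bar v_j,\bar v_j^2)=2(1,\tfrac18,\tfrac1{64})-(1,1,1).$$
This is possible because two velocities $c\pm d/2$ with opposite signs contribute $(0,d,2cd)$. With many such pairs, having distinct $c$ and small generic $d$, we obtain any vector in $\{0\}\times\R^2$. These data do not depend on $k$. With $e_j$ the canonical basis of $\Z^{\mathcal I}$, we set
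$$\nu^1=\sum_{\cB_1}\nu_je_j-e_B,\qquad\nu^2=\sum_{\cB_2}\nu_je_j+n(e_A-e_B)+2(e_D-e_G)-e_O,$$
and $\Gamma=\Z\nu^1+\Z\nu^2$. The entries of $\nu^1$ and of $\nu^2$ add up to zero. A vector $\ell\in\Z^{\mathcal I}$ with $\sum\ell_j=1$ is \emph{resonant} if it belongs to one of the disjoint classes $e_j+\Gamma$.

We shall choose, in this order, a large power $X$ of $n$, then $T=nX$, then negative powers $\zeta\le T^{-2}$ and $\zeta'\ll\zeta$ of $n$. The reference velocities outside the blocks are
$$\begin{array}{c|cccccccc}
j&S&G&D&O&Q&P&A&B\\\hline
\bar v_j&0&\frac18&1-2\zeta&1-\zeta&1-2\zeta'&1-\zeta'&1&1+\zeta
\end{array}$$
We fix constants $1\ll C_0\ll C_1\ll C_2\ll C_3$, depending on the blocks, and set $T_*=C_3T/\zeta'$. The \emph{box} is $\{|t|\le T_*,\ |x|\le3T_*\}$ and the \emph{central region} is $\{|t|,|x|\le C_0T\}$. The \emph{tube} of the beam $j$ is $\{|y_j-y_j^0|\le5C_1T\}$, where $y_P^0=-C_2T$, $y_Q^0=-2C_2T$ and $y_j^0=0$ otherwise.

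We take $\psi_S=-by^2/4$. The label of $S$ is denoted by $\xi=x/(1-bt/2)$, and
$$\sigma=(\sigma^1,\sigma^2)=(1,\sqrt2)\,h^{-1}(\xi+10T_*)^2 .$$
We single out two \emph{dependent} indices in each block. All the other velocities $v_j$, $j\ne S$, are free. They form a parameter $v$ in the cube $\cV$ of side $\zeta'^2$ centered at the reference values.

\begin{lem}\label{jets}
Let $-b/10\le\lambda_A\le0$ and $-b(1-\Lambda^{-1/10})\le\lambda_B\le-9b/10$. There are polynomials $\psi_j$, depending smoothly on $v\in\cV$, with $\psi_j'(0)=v_j$, $\psi_A''=\lambda_A$, $\psi_B''=\lambda_B$, such that the following holds. For $|y|\le20T_*$ we have $\psi_j''=\lambda_j+O(b^2n^*)$, where
$$\lambda_j=\lambda_B\hbox{ on }\cB_1,\qquad b\le\lambda_O\le nb,\qquad\lambda_j=-\tfrac b2+O(\tfrac bn)\hbox{ for the other }j\neq A,B.$$
In the box, with any fixed number of derivatives in $(t,x,v)$,
\begin{equation}\label{reson}
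\phi_j=v_jx-\tfrac12v_j^2t+O(bn^*),\qquad\nu^l\cdot\phi=\ep\sigma^l+O(\ep^2),\quad l=1,2 .
\end{equation}
\end{lem}
\begin{proof}
We look for $\psi_j=c_{j,0}+v_jy+\sum_{i=2}^{N_0}b^{i-1}c_{j,i}y^i$, and we match the Taylor expansions of $\nu^l\cdot\phi$ and $\ep\sigma^l$ at the origin. Degree $0$ is trivial. Degree $1$ prescribes $\sum\nu^l_jv_j$ and $\sum\nu^l_jv_j^2$. These conditions hold up to $O(n\zeta)$ at the reference values, and they determine the dependent velocities by the implicit function theorem.

By the eikonal equation, the part of degree $i\geq 2$ of $\phi_j$ is $b^{i-1}$ times the sum of $c_{j,i}(x-v_jt)^i$ and a polynomial determined by the lower coefficients. The part of degree $i$ of $\ep\sigma^l$ has coefficients $O(b^{i-1}\ep^{1/2})$. The polynomials $(x-v_jt)^i$, $j\in\cB_l$, span the homogeneous polynomials of degree $i\le N_0$. So each degree can be matched by using the coefficients in the blocks only, with $c_{j,i}=O(n^*)$. The remainder is $O(b^{N_0}n^*)$.

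In degree $2$ we start from $\lambda_j=\lambda_B$ on $\cB_1$, from $\lambda_O=-b/2+n(\lambda_A-\lambda_B)$, and from $\lambda_j=-b/2$ for the other $j\ne A,B$. The defect to be corrected is then $O(b\ep^{1/2})$ for $l=1$. It is $O(bn\zeta)$ for $l=2$, because $v_A,v_B,v_O$ differ by $O(\zeta)$.
\end{proof}

For $|y|\ge20T_*$ we interpolate smoothly between $\psi_j''$ and the constant $\lambda_j$. The following facts are read off from the velocities.
\begin{itemize}
\item[(G1)] Rays with $|y|\le T$ of two different beams in $\cB_1\cup\cB_2$ meet only in the central region.
\item[(G2)] The tubes of $P,Q$ avoid the central region, and they avoid the tube of $B$ for $t\ge-C_0T$. When one of them crosses $\{0\le\xi\le X\}$, it meets there only the tube of $S$. When it crosses the tube of $A$, it meets there only the tubes of $A,P,Q$.
\item[(G3)] For $|t|\ge T_*$ the tubes are ordered by their velocities, at mutual distances $\gtrsim\zeta'|t|$.
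\end{itemize}

Since the phases are curved, small divisors cannot be avoided. The next two lemmas show that they are harmless on average. We set $u_j=\partial_x\phi_j$, $\ep_1=\ep^{1/1000}$ and
$$\Omega_\ell=\partial_t(\ell\cdot\phi)+\tfrac12(\partial_x(\ell\cdot\phi))^2=\tfrac12(\ell\cdot u)^2-\tfrac12\sum\ell_ju_j^2 .$$

\begin{lem}\label{generic}
There is a cube $\cV_0\subset\cV$ of side $h$ at whose center $|\nabla_v\Omega_\ell|\ge\ep_1$, for all $(t,x)$ in the box and all nonresonant $\ell$ with $|\ell|\le\ep^{-1/11}$.
\end{lem}
\begin{proof}
Assume $|\nabla_v\Omega_\ell|<\ep_1$ at some point and let $\varkappa=\ell\cdot u$. We have $\nabla_v\Omega_\ell=-\sum\ell_j(u_j-\varkappa)\nabla_vu_j$. By \eqref{reson}, $\sum\nu_j^l\nabla_vu_j$ and $\sum\nu_j^lu_j\nabla_vu_j$ are $O(\ep^2)$, and the map sending $v$ to the free $u_j$ is $O(bn^*)$-close to the identity in $C^1$. We choose multipliers $c_l,c_l'=O(\ep^{-1})$ which cancel the dependent components, and we get
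\begin{equation}\label{lagr}
\Big|\ell_j(u_j-\varkappa)-\sum_{l=1,2}\nu_j^l\big(c_l(u_j-\varkappa)+c_l'\big)\Big|\lesssim\ep_1,\qquad j\ne S .
\end{equation}
For all $j\in\cB_l$ except at most one, $|u_j-\varkappa|\sim\langle\varkappa\rangle$. For these $j$ the number $c_l+c_l'/(u_j-\varkappa)$ is within $O(\ep_1/\langle\varkappa\rangle)$ of an integer.

\emph{First case: $|c_l'|\ge\ep_1^{1/2}\langle\varkappa\rangle$ for some $l$.} For given $(t,x,\varkappa,c_l,c_l')$, the last property restricts each of these $u_j$ to a set of measure $\lesssim\ep_1+\ep_1\langle\varkappa\rangle/|c_l'|\lesssim\ep_1^{1/2}$. We may assume that the five parameters lie on a grid of mesh $\ep^3$, which has at most $\ep^{-20}$ points. So this case occurs only for a set of $v$ of relative measure at most $\ep^{-20}(n^*\ep_1^{1/2})^{N_0-3}\ll1$. We choose the center of $\cV_0$ outside this set.

\emph{Second case: $|c_l'|<\ep_1^{1/2}\langle\varkappa\rangle$ for $l=1,2$.} Then $c_l$ is within $O(\ep_1^{1/2})$ of an integer $m_l$. By \eqref{lagr}, the vector $\ell'=\ell-m_1\nu^1-m_2\nu^2$ satisfies $|\ell_j'||u_j-\varkappa|\lesssim n\ep_1^{1/2}\langle\varkappa\rangle$ for $j\ne S$. The $u_j$ are $\zeta'/2$-separated. So either $\ell'=e_S$, or $\ell'$ is supported on $\{S,j\}$ for one $j$ with $|u_j-\varkappa|\lesssim n\ep_1^{1/2}$. By \eqref{reson}, $\ell'\cdot u=\varkappa+O(\ep^{1/4})$, while $\ell'\cdot u-u_j=\ell_S'(u_S-u_j)$. Hence $\ell'=e_j$, and $\ell$ is resonant.
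\end{proof}

We denote by $\mathbb E_v$ the average over $\cV_0$.

\begin{lem}\label{average}
Let $\ell$ be nonresonant, $|\ell|\le\ep^{-1/11}$, and let $\Phi=\ell\cdot\phi+\ep\varpi y_i$, with $i\in\mathcal I$ and $|\varpi|\le\ep^{-0.51}$. If $\mathsf G(t,x;v)$ is supported in the box, then
$$\mathbb E_v[\mathsf Ge^{i\Phi/\ep}]^2\lap\ep^{0.66}|\ell|^4\,\mathbb E_v\big(\|\mathsf G\|_{L^2_{t,x}}^2+h^2\|\nabla_{x,v}\mathsf G\|^2_{L^2_{t,x}}\big).$$
\end{lem}
\begin{proof}
Let $\lambda'=\ep_1/(n^*|\ell|)$ and $\lambda=\lambda'/(n^*|\ell|)$, with large powers of $n$. Notice that $h\ll\lambda$. We use a smooth partition of unity in $(t,x)$ into squares of side $\lambda$. By the Cauchy--Schwarz inequality this costs a factor $n^*|\ell|^4\ep_1^{-2}$.

On one square, $\Phi_x$ stays within $\lambda'/10$ of a constant $\eta_*$. The product of $e^{i\Phi/\ep}$ with a cut-off has frequencies $\eta/\ep$ with $|\eta-\eta_*|\le\lambda'/2$, up to $O(\ep^{10})$. So the frequencies with $|\eta-\eta_*|\ge\lambda'$ have $L^2_{t,x}$ norm $\lesssim(\ep/\lambda')(\|\partial_x\mathsf G\|_{L^2}+\lambda^{-1}\|\mathsf G\|_{L^2})$, which is acceptable.

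For the other frequencies we select a coordinate $\rho$ of $v$ such that $|\partial_\rho\Omega_\ell|\gtrsim\ep_1$ at the center. The Fourier transform of $\int_Ie^{-it\ep\partial_x^2/2}(\mathsf Ge^{i\Phi/\ep})dt$ is an oscillatory integral with phase
$$\Psi=\Phi-x\eta+\tfrac12t\eta^2,\qquad z=(t,x),\quad w=(\eta,\rho).$$
Its mixed Hessian $M$ at the center has determinant $\Phi_{t\rho}+\Phi_x\Phi_{x\rho}=\partial_\rho\Omega_\ell+O(\ep^{1/3})$, hence $|M^{-1}|\le n^*|\ell|/\ep_1$. Lemma~\ref{hor} applies. If $\mathsf G$ does not depend on $\rho$, it bounds the mean square in $\rho$ of the $L^2_x$ norm by $C\ep h^{-1}\ep_1^{-1}\|\mathsf G\|^2_{L^2(I\times\R)}$. In general we write $\mathsf G(\rho)=\mathsf G(\rho')+\int_{\rho'}^\rho\partial_\rho\mathsf G$, use the Minkowski inequality and average in $\rho'$. It remains to sum over $I$ and to notice that $\ep h^{-1}\ep_1^{-3}\le\ep^{0.66}$.
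\end{proof}

\section{The averaged system and the transfer of mass}
In the box we look for an approximate solution $\cU(t,x,\theta(t,x))$, where $\theta(t,x)=\phi/\ep+\theta^0$ with $\theta^0\in\T^{\mathcal I}$, and
$$\cU(t,x,\theta)=a_S(t,x,\nu\cdot\theta)e^{i\theta_S}+\sum_{j\ne S}a_j(t,x)e^{i\theta_j},\qquad\nu\cdot\theta=(\nu^1\cdot\theta,\nu^2\cdot\theta).$$
Thus $a_S$ depends on an extra variable $\varsigma\in\T^2$. By \eqref{reson}, $\nu\cdot\theta(t,x)$ is constant along the rays of $S$ up to $O(\ep)$. Let $F_\ell$ be the Fourier coefficients of $F(\cU)$ in $\theta$. The \emph{averaged system} is
\begin{equation}\label{avg}
i\partial_t\tilde a_j=J_j^{1/2}F_{e_j}\quad(j\ne S),\qquad i\partial_t\tilde a_S=J_S^{1/2}\sum_{m\in\Z^2}F_{e_S+m\cdot\nu}e^{im\cdot\varsigma}.
\end{equation}
The last sum is the mean of $F(\cU)e^{-i\theta_S}$ over $\{\nu\cdot\theta=\varsigma\}$. Since $\nu\cdot\theta$ does not involve $\theta_S$, it is a real multiple of $a_S$. Hence $|\tilde a_S|=s(\xi,\varsigma)$ is independent of time, and \emph{we are free to prescribe it}. Moreover $F_{e_j}=\partial H/\partial\bar a_j$, where $H$ is the mean over $\T^{\mathcal I}$ of $\frac2p|\cU|^p$. The function $H$ is $C^4$, and it depends on $a_S$ only through $|a_S|$. Its invariance under rotations of the amplitudes has the following consequences.
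\begin{itemize}
\item[(R1)] Where $s$ is independent of $\varsigma$, or where all the block amplitudes vanish, $F_{e_j}=\omega_ja_j$ with $\omega_j$ real and depending only on the moduli. So $|\tilde a_j|$ is constant along rays and the arguments are found by integration. As a function of the amplitudes $\omega_j$ is $C^2$, and it is $C^3$ where $a_j\neq0$.
\item[(R2)] Where $s$ depends on $\varsigma$ only through $\varsigma^l$, we have $\partial_t|\tilde a_j|^2=-\nu_j^lJ_j\mathsf R$ for a single function $\mathsf R$. It vanishes if $a_j=0$ for some $j$ with $\nu_j^l\ne0$. Hence, for four distinct indices $j_1,\dots,j_4\in\cB_l$,
\begin{equation}\label{rate}
|\mathsf R|\lesssim|a_{j_1}a_{j_2}a_{j_3}a_{j_4}|\,(1+\max_j|a_j|)^{\alpha-2}.
\end{equation}
Also $H$ is even in $a_D$ and in $a_G$. So these amplitudes vanish along a whole ray if they vanish at one of its points.
\end{itemize}

We first construct a steady solution in the limit $b=0$.

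\begin{lem}\label{steady}
If $X$ is a large enough power of $n$, there is a smooth function $0\le s(\xi,\varsigma)\le3$, supported in $0\le\xi\le X$, with the following properties. It depends on $\varsigma^1$ only for $\xi\in[1,2]$, and on $\varsigma^2$ only for $\xi\in[3,X-1]$. Its derivatives of any fixed order in $(\xi,\varsigma,v)$ are $O(n^*)$. The solution to
\begin{equation}\label{ode}
iv_j\frac{da_j}{d\xi}=\frac{\partial H}{\partial\bar a_j},\qquad j\neq S,
\end{equation}
with $a_A(0)=1$, with $a_j(0)=10n^{-1/2}$ on $\cB_1\cup\cB_2\cup\{D,G\}$ and $a_j(0)=0$ otherwise, satisfies $|a_B(X)|=1+O(1/n)$. All its components except $a_A,a_B$ are $O(n^{-1/2})$.
\end{lem}
\begin{proof}
We use successively $\nu=\nu^1$, which creates the beam $j_0=B$, and $\nu=\nu^2$, which creates $j_0=O$. In both cases $\nu_{j_0}=-1$. If $f_j$ are the initial values of $v_j|a_j|^2$, we want the moduli to follow the curve
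$$\mathsf A_j(\varrho)=\big((f_j-\nu_j\varrho^2)/v_j\big)^{1/2},\qquad0\le\varrho\le\varrho_1 .$$
For $\nu^1$, $\varrho_1$ will be a small negative power of $n$. For $\nu^2$ we take $n\varrho_1^2=v_A-1/n$. Along the curve $\Sigma=\sum\mathsf A_j\in[\frac12,2]$, and $\mathsf A_j\ge1/n^*$ whenever $\nu_j\ne0$ and $j\ne j_0$.

\emph{Step One: a lower bound for the coupling.} Let $Z=\sum\mathsf A_je^{i\theta_j}$ and $s_0>\Sigma$. By the binomial series, the Fourier coefficient of index $\nu$ of $|s_0e^{i\theta_S}+Z|^p$ is
\begin{equation}\label{series}
c=\sum_{i\ge0}\binom{p/2}{i}^2s_0^{p-2i}\,\Sigma^{2i}\sum_{\mathbf m}\mathbb P_i(\mathbf m)\mathbb P_i(\mathbf m-\nu),
\end{equation}
where $\mathbb P_i$ is the multinomial law with $i$ trials and probabilities $\pi_j=\mathsf A_j/\Sigma$. Only $i\ge3$ contributes, so all the terms of $\partial_{s_0}c$ have the same sign.

We fix $i=n^*$ such that $i\pi_j\ge n^3$ whenever $\nu_j\ne0$ and $j\ne j_0$, and we take $s_0=\Sigma+1/i$. Let $\mathbf m$ maximize $\mathbb P_i$. Then $\mathbb P_i(\mathbf m)\ge(i+1)^{-|\mathcal I|}$ and $\mathbf m_j=i\pi_j+O(1)$. Since $|\nu_j|\le n$ and $\sum\nu_j=0$,
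$$\frac{\mathbb P_i(\mathbf m-\nu)}{\mathbb P_i(\mathbf m)}=\prod_j\frac{\pi_j^{-\nu_j}\mathbf m_j!}{(\mathbf m_j-\nu_j)!}\gtrsim\min(1,i\pi_{j_0}).$$
As $2<p/2<3$ is not an integer, $\binom{p/2}i^2\sim i^{-p-2}$. We obtain $|\partial_{s_0}c|\ge\mathsf A_{j_0}/n^*$.

\emph{Step Two: choice of the grating.} For $\nu=\nu^l$ we take $s=s_0+s_1\cos(\varsigma^l-\varsigma_0)$ with $|s_1|\le1/(2i)$. If $a_j=\mathsf A_je^{i\vartheta_j}$, then $H$ is a function of $s_0,s_1,\mathsf A$ and $\vartheta=\sum\nu_j\vartheta_j+\varsigma_0$. It is smooth with derivatives $O(n^*)$, because $|\cU|\ge1/(2i)$. The system \eqref{ode} becomes
$$(\varrho^2)'=-\partial_\vartheta H,\qquad v_j\vartheta_j'=-\frac{\partial_{\mathsf A_j}H}{2\mathsf A_j}.$$
We shall keep $\vartheta=\pi/2$. The function $H$ is even in $\vartheta$, and it is invariant under $(\mathsf A_{j_0},\vartheta)\mapsto(-\mathsf A_{j_0},\vartheta+\pi)$. Hence at $\vartheta=\pi/2$ it is even in $\mathsf A_{j_0}$. It is also even in $\mathsf A_j$ if $\nu_j=0$. So the equations for the $\vartheta_j$ are not singular.

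Moreover $-\partial_\vartheta H=s_1\mathsf A_{j_0}\mathsf w(\varrho,s_1)$, with $\mathsf w$ smooth and $\mathsf w(\varrho,0)=2\partial_{s_0}c/(p\mathsf A_{j_0})$. By Step One, for any smooth $\varrho(\xi)$ with $|\varrho'|\le1/n^*$, we can solve $s_1\mathsf w=2v_{j_0}^{1/2}\varrho'$ for $s_1(\xi)$. Then we integrate the equations for the $\vartheta_j$, and we define $\varsigma_0(\xi)$ by $\vartheta=\pi/2$.

We let $\varrho$ increase from $0$ to $\varrho_1$ and be constant near the ends of the interval. The bound on $\varrho'$ is met on $[1,2]$ by taking $\varrho_1$ small, and then on $[3,X-1]$ by taking $X$ large. Elsewhere we extend $s$ smoothly and independently of $\varsigma$, which does not change the moduli.
\end{proof}

Next we describe the incoming core. Let $I=[-T,0]$, and let $c_*$ be the constant defined after \eqref{plate} below, which depends only on $k$. A profile $\fa e^{-i\vartheta}$, with $\vartheta$ real and $\fa$ supported in $|y|\le3C_1T$, is \emph{admissible} if
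\begin{gather}
|\fa|\le\zeta^{-1},\qquad\|\fa\|_{C^3}\le E,\qquad\|\vartheta\|_{C^2}+\|\vartheta\|_{C^3(I)}\le\Lambda^2,\label{H1}\\
|\mathsf m-1|\le bT,\quad|\mathsf m'|+|\mathsf m'''|\le b,\quad|\mathsf m''|\le b^2\quad\hbox{on }I,\hbox{ where }\mathsf m=|\fa|,\label{H2}\\
|\partial_y\arg(\fa e^{-i\vartheta})-c_*|\le\zeta'^{-1/3}\quad\hbox{on }I.\label{H3}
\end{gather}
The norms of $\vartheta$ are taken on the tube.

\begin{prop}\label{collision}
Let $v\in\cV$, and let $\tilde a_A(-T_*)=\fa e^{-i\vartheta}$ be admissible. There is a solution to \eqref{avg} for $|t|\le T_*$, up to an error $\lap h$ in the equation for $A$, with the following properties.
\begin{enumerate}
\item The profiles of $B,O$ vanish at $t=-T_*$. For $j\neq A,P,Q$ the profiles are supported in $|y|\le T$, and for $j=P,Q$ in $|y-y_j^0|\le10T$. At $t=-T_*$ the beams other than $A$ have total mass $O(T/n)$.
\item We have $|\cU|\le n^*$ and
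\begin{equation}\label{reg}
|\partial_x^i\partial_\theta^l\cU|\lap h^{-i}\ \ (i\le2,\ i+l\le3),\qquad|\nabla_v\partial_\theta^l\cU|\lap h^{-1}\ \ (l\le2).
\end{equation}
For $j\ne Q$ the first derivatives of $a_j$ in $(t,x)$ are $\lap1$, also after two derivatives in $\varsigma$.
\item We have $\tilde a_B(T_*)=\fa_Be^{-i\vartheta_B}$, where $|\fa_B|\le\zeta^{-1/2}$ and $\|\fa_B\|_{C^3}\le E$. These two bounds depend only on \eqref{H2}. On an interval $I_B\subset I$ of length $T-O(X)$ the function $\mathsf m_B=|\fa_B|$ satisfies
$$\mathsf m_B=1+O(1/n),\qquad|\mathsf m_B'|+|\mathsf m_B'''|\le Eb,\qquad|\mathsf m_B''|\le Eb^2,$$
and $|\partial_y\arg\tilde a_B(T_*)|\le\zeta'^{-1/4}$. Moreover $\|\vartheta_B\|_{C^2}+\|\vartheta_B\|_{C^3(I_B)}\le E$.
\item The pair $(\fa_B,\vartheta_B)$ does not depend on $\vartheta$, and it is an $E$-Lipschitz function of $\fa$ for the $C^1$ norms. The map $(\fa,\vartheta)\mapsto\cU$ is Lipschitz from $C^1$ to $L^\infty$, with constant $\lap1$.
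\end{enumerate}
\end{prop}
\begin{proof}
For $j\ne S$ we denote by $t_j$ the time at which a ray of the beam $j$ crosses $\xi=0$, so that $t_j=t-\xi/v_j+O(bn^*)$. Let $X'=20X$. On $\xi=0$ we prescribe $a_B=a_O=0$, and $a_j=10n^{-1/2}\chi^j(t)$ for $j\in\cB_1\cup\cB_2\cup\{D,G\}$. The cut-offs $\chi^j$ are smooth and are chosen as follows.
\begin{itemize}
\item In the blocks, $\chi^j=1$ on $[X',T-X']$.
\item For $G$, $\chi^G=1$ on $[2X',T-X']$.
\item For $D$, $\chi^D=1$ on $[X',T-2X']$.
\end{itemize}
Each cut-off vanishes outside the $\zeta$-neighborhood of its interval. We take $\tilde a_S(-T_*)=s$ from Lemma~\ref{steady}. By (R1) this determines the moduli of all these beams for $\xi<0$.
\\
\\
\emph{Step One: the beams $P,Q$ can be chosen so that $\arg a_A$ is constant on $\xi=0$, $2\le t\le T-2$.}
\\
\\
Let $z_j=y_j-y_j^0$. We take $|\tilde a_P|^2=\chi(z_P)^2\mathsf f(z_P)$, where $\chi=1$ on $[-T,T]$, $\chi$ is supported in $[-2T,2T]$, and $\mathsf f$ is an unknown function close to $1/n$. For the moment $|\tilde a_Q|^2$ vanishes for $z_Q<0$, equals $1/n$ on $[0,9T]$, and is cut off smoothly before $10T$. Both profiles are real at $t=-T_*$.

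Let $\omega(|a_A|^2,|a_P|^2,|a_Q|^2)$ be the value of $\omega_A$ when only these three beams are present. The expansion used in \eqref{series}, now with $A$ dominant, shows that $\omega$ is smooth near $(1,0,0)$, and that
$$\partial_2\partial_3\omega(1,0,0)=\tfrac8p\tbinom{p/2}2^2\big(\tfrac p2-2\big)>0 .$$
Hence $\mathsf g(\mathsf f)=\omega(1,\mathsf f,\frac1n)-\omega(1,\mathsf f,0)-\omega(1,0,\frac1n)+\omega(1,0,0)$ satisfies $\mathsf g'\sim1/n$.

By (G2), the effect of $P,Q$ on the ray of $A$ with label $y\in I$ is a factor $e^{-i\Theta(y)}$, where $\Theta=\int(\omega-|a_A|^\alpha)dt$. Along this ray $z_P$ and $z_Q$ increase at speeds $\zeta'(1+O(\zeta'))$ and $2\zeta'(1+O(\zeta'))$. The ray meets the jump of $Q$ at $z_P=z(y)=y/2+o(1)$, and it leaves $P$ before $z_Q$ reaches $9T$. We use $z_Q$ as variable of integration in the part of $\Theta$ that is present without $P$, and $z_P$ in the rest. After this change of variables the integrands depend slowly on $y$, and the main term of $\Theta'$ comes from the position of the jump:
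\begin{equation}\label{plate}
-2\zeta'\,\Theta'(y)=\mathsf g(\mathsf f(z(y)))+\mathsf r[\mathsf f](y).
\end{equation}
The remainder consists of a smooth function of $\mathsf f(z(y))$ and of integrals of smooth functions of $\mathsf f$, with coefficients involving $\mathsf m$ and $\mathsf m'$. Its size and its Lipschitz constant in $L^\infty$ are $O(\zeta')$. We define $c_*=-\mathsf g(1/n)/(2\zeta')$.

The other contributions to $\arg a_A$ before $\xi=0$ have derivative bounded by a power of $n$ independent of $\zeta'$. By \eqref{H3}, if $\zeta'$ is small, we therefore need $\Theta'$ to be a given function on $I$ which is within $2\zeta'^{-1/3}$ of $c_*$ and has $C^2$ norm $\lap1$. We extend $\mathsf f-1/n$ from $z(I)$ by a linear operator bounded on $C^0$ and $C^2$, and we solve \eqref{plate} by contraction. We get $\mathsf f=1/n+O(n\zeta'^{2/3})$. By differentiating the equation, $\|\mathsf f\|_{C^2}\lap1$. Also $\mathsf f\in L^\infty$ depends in a Lipschitz way on $v$ and on $(\fa,\vartheta)\in C^1$, with constant $\lap1$.

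Finally we smooth out the jump of $Q$ at scale $h$. This changes $\Theta$ by $O(hn^*)$. We restore the previous value on $[-T+1,-1]$ by rotating $\tilde a_A$ during a unit time interval, after $P,Q$ have passed. This is the error allowed in the statement.
\\
\\
\emph{Step Two: solution in the strip $0\le\xi\le X$.}
\\
\\
By (G2) we may ignore $P,Q$. We solve \eqref{avg} as a semilinear hyperbolic system with evolution variable $\xi$. Let $c$ be the constant argument from Step One. The rotation of $a_A$ by $c$ and of $a_O$ by $nc$ is a symmetry of $H$, and $a_O=0$ on $\xi=0$. So we may assume $c=0$, and \emph{the amplitude $a_B$ in the strip depends only on $\mathsf m|_I$}.

The slowest beam is $G$ and the fastest is $B$. Hence
$$\mathcal D=\{0\le\xi\le X,\ t_G\ge2X',\ t_B\le T-2X'\}$$
is a domain of determinacy. On it the coefficients and the data differ from those of Lemma~\ref{steady} by $O(bn^*)$. The coefficients depend on $t$ only through $bt$. We differentiate the system in $t$ and use \eqref{H2} and the Gronwall lemma. We obtain that the solution in $\mathcal D$ is $O(Eb)$-close to the steady one, and
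\begin{equation}\label{slow}
|\partial_ta_j|+|\partial_t^3a_j|\le Eb,\qquad|\partial_t^2a_j|\le Eb^2\qquad\hbox{in }\mathcal D,\quad j\neq S.
\end{equation}

We need an a-priori bound outside $\mathcal D$. The moduli of the profiles change only for $\xi\in[1,2]\cup[3,X-1]$, and only on rays of $A$ with label in $I$. On $[1,2]$, \eqref{rate} and a continuity argument give $|\mathsf R|\lesssim n^{-2}$. So at $\xi=3$ all the amplitudes except $a_A,a_S$ are $O(n^{-1/2})$.

On $[3,X-1]$ assume that $|a_j|\le1$ for $j\in\cB_2$. Since $\alpha-2<2$, integration of \eqref{rate} along the rays bounds all the amplitudes that take part in the transfer, and $\mathsf R$, by $(nX)^C$. Now $\mathsf R$ vanishes unless $a_Da_G\ne0$, which forces $t_G\ge2X'-\zeta$ and $t_D\le T-2X'+\zeta$. As $t_B-t_D=O(\zeta X)$, this region is the union of $\mathcal D$ and two thin layers. A ray of $\cB_2$ crosses these layers in a length $O(\zeta X)$. Therefore $|a_j|^2\lesssim1/n+\zeta X(nX)^C$ for $j\in\cB_2$, which closes the continuity argument if $\zeta$ is small.

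So the solution exists in the whole strip. By the Gronwall lemma it is bounded by $E$ in $C^3$, once a phase factor is removed from $A$ on the rays which do not meet the blocks. We let $\fa_B$ be the profile of $B$ at $\xi=X$. The bounds on $\fa_B$ and $\mathsf m_B$ follow.
\\
\\
\emph{Step Three: the phase of $B$.}
\\
\\
For $\xi>X$ we use (R1), and we set $\vartheta_B=\int\omega_Bdt$. The bounds on $\vartheta_B$ by $E$ are clear, but for the first derivative we need a polynomial bound.

A ray of $B$ meets at position $\xi$ the ray of the beam $j$ with $t_j=t_B-d_j\xi+O(bn^*)$, where $d_j=1/v_j-1/v_B>0$. Among the beams that it meets, $d_A$ is the smallest of these numbers, and their ratios are bounded away from $1$. Let $t_B\le T-3X'$. By \eqref{slow}, the moduli met by the ray have derivative $O(Eb)$ for $t_j\ge3X'$. For $j\ne A$ they vanish for $t_j\le0$.

If moreover $t_B\ge CX'$ with $C$ large, then the arcs $\{0\le t_j\le3X'\}$, $j\ne A$, and $\{t_A\le3X'\}$ of the ray are disjoint. These two conditions on $t_B$ define $I_B$. On each arc only one modulus varies quickly, and it is a function of $y_j$. Therefore $\partial_y\omega_B=(v_B-v_j)^{-1}\partial_t\omega_B+O(Eb)$ on the arc, in the coordinates $(t,y)$ of $B$. Off the arcs $\partial_y\omega_B=O(Eb)$. By integration $|\vartheta_B'|\lesssim\zeta^{-1}\sup|\omega_B|+1$. This is at most $\frac12\zeta'^{-1/4}$ if $\zeta'$ is small, and (3) is proved.
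\\
\\
\emph{Step Four: conclusion.}
\\
\\
The remaining phases, and $\tilde a_S$, are obtained by integration along rays. The only scale finer than $\Lambda^{-C}$ is the edge of $Q$. The other rays cross it transversally, so $\int|\partial_xa_Q|dt\lap1$ along them. This gives (2), by differentiating the equations. Point (1) is clear, since the mass of $S$ is $O(X)=O(T/n)$. Point (4) follows from Step One and from the Gronwall lemma for differences in Step Two.
\end{proof}

For a function of $(t,x,\theta)$, the superscript ${\rm nr}$ denotes the sum of its nonresonant harmonics, evaluated at $\theta(t,x)$. The projection on a class $e_j+\Gamma$ is an average over a subgroup of $\T^{\mathcal I}$ against a character. So the nonresonant projection is bounded on $L^\infty_\theta$, and it commutes with multiplication by functions of $\nu\cdot\theta$.

\begin{lem}\label{choice}
Given an admissible profile, we can choose $v$ and $\theta^0$, with $\theta^0_A=0$, so that $\|F(\cU)^{\rm nr}\|_\cN\lap\ep^{3/11}$, and so that for every $i\in\mathcal I$ and every $z(t,y_i)$ supported in the tube of $i$,
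\begin{equation}\label{linnr}
\big\|\big(F'(\cU)[e^{i\theta_i}J_i^{-1/2}z]\big)^{\rm nr}\big\|_\cN\lap\ep^{1/100}\|z\|_\cZ .
\end{equation}
\end{lem}
\begin{proof}
We average over $\cV_0\times\T^{\mathcal I}$. Different harmonics are orthogonal in $\theta^0$. By \eqref{reg}, the harmonics of $F(\cU)$ with $|\ell|>\ep^{-1/11}$ have mean square $\lap\ep^{6/11}$ in $L^2_{t,x}$. Also $\sum|\ell|^4(|F_\ell|^2+h^2|\nabla_{x,v}F_\ell|^2)\lap1$. By Lemma~\ref{average} and \eqref{RM}, the other nonresonant harmonics have mean square $\lap\ep^{0.66}$ in $\cN$.

The function in \eqref{linnr} has the form $\mathsf G_+z+\mathsf G_-\bar z$, where $\mathsf G_\pm$ are Lipschitz in $\theta$ and contain a cut-off to a neighborhood of the tube. We replace $\mathsf G_\pm$ by their Fej\'er means of order $\ep^{-1/100}$. We expand $z=\sum z_\varpi(t)e^{i\varpi y_i}$ on an interval of length $20C_1T$, and we discard the frequencies $|\varpi|>\ep^{-0.51}$. Both errors are $\lap\ep^{1/100}\|z\|_\cZ$ in $L^1_tL^2_x$.

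By Lemma~\ref{average} and \eqref{RM}, the mean of $\sum_\varpi\|\mathsf G_\pm e^{i\varpi y_i}\|_\cN^2$ is $\lap\ep^{0.66-0.04-0.51}=\ep^{0.11}$. We fix $(v,\theta^0)$ where all these finitely many quantities are at most a constant times the bounds on their means. The sequences $(z_\varpi)$ and $(z_\varpi')$ are $\lap\ep^{-0.01}\|z\|_\cZ$ in $\ell^2$. We write $z_\varpi(t)=z_\varpi(-T_*)+\int_{-T_*}^tz_\varpi'$, and \eqref{linnr} follows by the Cauchy--Schwarz inequality. Adding the same constant to all the $\theta_j^0$ does not change the norms, so we may assume $\theta_A^0=0$.
\end{proof}

\section{The approximate solution}\label{approx}
We fix $k_1>k_0$. The collisions $k=k_1,k_1-1,\dots,k_0+1$ occur in this order. We work from the beginning of the box $k_1$ up to the time $-\tau_{k_0}$, and all bounds are uniform in $k_1$. The first core has phase zero and equals $\tau_{k_1}^{-\gamma/2}$ on a distinguished interval of length $\tau_{k_1}^\gamma$. It is cut off smoothly within distance $\tau_{k_1}^\gamma/T$ of this interval.
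\\
\\
\emph{Step One: the induction.}
\\
\\
Assume that a free beam with quadratic phase is going to reach the time $-\tau_k$ with a distinguished interval of length $\mathsf L_k$, and with modulus $\mu^{1/\alpha}$ at its midpoint. We take $-\tau_k$ as origin of time, and $1/\mu$, $\mathsf L_k/T$, $\mu^{1/\alpha}$ as units of time, length and amplitude. Then
$$\ep=\frac{T^2}{\mu\mathsf L_k^2},\qquad b:=\frac1{\mu\tau_k},$$
and the original time $0$ becomes $1/b$.

At $t=-T_*$ we move a factor $e^{icy}$ from the profile to $e^{i\phi/\ep}$, so that the derivative of the argument of the profile equals $c_*$ at the midpoint. The phase remains quadratic, and all the rays change their velocity by $O(\ep|c|)$. By a translation, a Galilean boost and a constant rotation, the distinguished interval becomes $I$ and the beam becomes the beam $A$ of Section~\ref{phases}. With $\rho_k=\tau_{k-1}/\tau_k\geq\Lambda^{-1/10}$, we define $\lambda_B$ by
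$$1+\lambda_B\mu(\tau_k-\tau_{k-1})=\rho_k^\gamma .$$
Then $1+\lambda_B/b=(\rho_k^\gamma-\rho_k)/(1-\rho_k)$. Since $\gamma<1$, both $\lambda_B$ and the next $\lambda_A$ are as required in Lemma~\ref{jets}.

We apply Proposition~\ref{collision} and Lemma~\ref{choice}. The beams other than $A,B,O$ are continued as free beams for $t\le-T_*$, and we call them \emph{incoming}. All the beams are continued as free beams for $t\ge T_*$. The beam $B$, with the interval $I_B$, is the next core, and the others are called \emph{outgoing}. We count $B$ as a beam of the collision $k$ until the next box. By Lemma~\ref{jets}, $J_j\sim1+t\lambda_j\gtrsim\Lambda^{-1/10}$ during the whole life of each beam, so there are no caustics.

We have $\mathsf L_{k-1}=\rho_k^\gamma\mathsf L_k(1+O(k^{-2}))$, and the mass on the distinguished interval changes by a factor $1+O(k^{-2})$. Hence this mass is always $1+O(1/k_0)$, and $\mathsf L_k\sim\tau_k^\gamma$, $\mu\sim\tau_k^{\delta-1}$. This gives \eqref{param}. The $L^2$ norms in the two systems of units differ by a factor $\sim T^{1/2}$, and so do the $\cS$ norms (with $\ep=1$ in the original units).

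It remains to check that the new core is admissible. During its flight $\vartheta_B$ increases by $|\fa_B|^\alpha\int J_B^{-\alpha/2}dt$, and the integral is $O(\Lambda^{11/10})$. On $I_B$ this increment has second derivative $O(Eb^2\Lambda^{11/10})$, which is negligible. So \eqref{H1} and \eqref{H3} follow from Proposition~\ref{collision}(3). So does \eqref{H2}, because $b_{k-1}/b_k$ is a positive power of $\tau_k$. All these inequalities hold with room to spare.

We denote by $U_0$ the sum of all the beams, in the original variables.
\\
\\
\emph{Step Two: tubes meet only in their own box.}
\\
\\
The unit of velocity of the collision $k$ is $\mathsf V_k\sim\tau_k^{\gamma+\delta-1}/T$. Both $\mathsf V_k/\mathsf V_{k+1}$ and $\mathsf V_{k+1}\tau_{k+1}/(\mathsf V_k\tau_k)$ are at least a positive power of $\tau_k$.

The incoming beams are slower than $A$. By (G3) they lie to the right of the line followed by $A$, at a distance at least $\mathsf V_k|t+\tau_k|/n^*$. Up to the end of the box $k+1$, all the tubes of the collision $k+1$ are within $n^*\mathsf V_{k+1}|t|$ of this line. So they lie to the left of the incoming tubes of the collision $k$.

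Likewise $B$ is the fastest beam. So the outgoing tubes of the collision $k+1$ lie to the left of the same line, at a distance at least $\mathsf V_{k+1}|t+\tau_{k+1}|/n^*$. From the box $k$ on, the tubes of the collision $k$ are within $n^*\mathsf V_k\tau_k$ of it.

Hence at each time we see, from left to right, the outgoing tubes of the past collisions, then the core or the current collision, then the incoming tubes of the future collisions. We translate so that the last collision takes place at $x=0$. For $t$ between the beginnings of the boxes $k$ and $k-1$, the core or the current collision lies in
\begin{equation}\label{where}
|x|\le n^*\tau_k^{\gamma+\delta}\le|t|^\beta .
\end{equation}
The system \eqref{avg} conserves the sum of the masses of the beams. So all the other beams have total mass $O(1/k_0)$.
\\
\\
\emph{Step Three: a family of corrections.}
\\
\\
Let $N_4=N_4(\alpha)$ be a constant to be fixed later. Let $\mathcal K$ be the set of families $q=(q_k)_{k_0<k\le k_1}$ such that
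$${\rm supp}\,q_k\subset\{|y|\le2C_1T+1\},\qquad\|q_k\|_{W^{4,\infty}}\le\Lambda_k^{N_4}\ep_k^{0.26}.$$
It is convex, and compact in $C^1$. We define $U_q$ as we did $U_0$, with the same units, phases and $\theta^0$, except that at the end of the box $k$ we replace $\fa_B$ by $\fa_B+q_k$. Thus $U_q$ jumps at these times.

By Proposition~\ref{collision}(4), the $C^1$ distance $\mathsf d_k$ between this new $\fa_B+q_k$ and the unperturbed $\fa_B$ satisfies $\mathsf d_k\le E\mathsf d_{k+1}+\|q_k\|_{C^1}$. Hence $\mathsf d_k\le2\Lambda_k^{N_4}\ep_k^{0.26}$ by induction, and the cores remain admissible. All the profiles of the collision $k$ satisfy
\begin{equation}\label{diff}
|\tilde a_{j,q}-\tilde a_{j,0}|\lap\ep^{0.26},\qquad|\partial_y^i\tilde a_{j,q}|\lap h^{-i},\quad i\le2 .
\end{equation}
Here $\tilde a_S$ is evaluated at $\varsigma=\nu\cdot\theta$. These bounds hold during the whole life of the beams, since $\int J^{-\alpha/2}dt\lap1$ for $\alpha>2$. In the original variables a beam of the collision $k$ has modulus $\lap\tau_k^{-1/\alpha}\min(1,\tau_k/|t|)^{1/2}$. Therefore
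\begin{equation}\label{sup}
\sum_{\rm beams}\|a_j(t)\|_{L^\infty}\le|t|^{-1/\alpha+C\delta},\qquad C=C(\alpha).
\end{equation}

\begin{lem}\label{residual}
Let $q\in\mathcal K$, and let $\mathcal R_k$ be the part of $(i\partial_t+\frac12\partial_x^2)U_q-F(U_q)$ carried by the beams of the collision $k$, jumps excluded. In the box $\|\mathcal R_k\|_\cN\lap\ep^{0.27}$. Outside the box $\|\mathcal R_k\|_{L^1_tL^2_x}\lap\ep^{1/3}$, and the times before $t\le-2\tau_k$ contribute $\lap\ep^{1/3}\tau_k/|t|$.
\end{lem}
\begin{proof}
We use the rescaled variables. By \eqref{ray} and \eqref{diff}, the dispersive term of each beam is $\lap\ep h^{-2}(1+t\lambda_j)^{-2}$ in $L^2$. This proves the claims outside the box. In the box there remain the nonresonant harmonics, and the harmonics $e_j+m\cdot\nu$ with $j\ne S$ and $m\ne0$.

For the first ones we write $F(\cU_q)=F(\cU_0)+F'(\cU_0)[\cU_q-\cU_0]+O(\Lambda^C\ep^{0.52})$. By \eqref{diff} and interpolation, the functions $z=\tilde a_{j,q}-\tilde a_{j,0}$ satisfy $\ep^{1/2}|z_y|\lap\ep^{0.63}h^{-1}\le\ep^{0.26}$. Together with \eqref{avg}, this gives $\|z\|_\cZ\lap\ep^{0.26}$. We conclude by Lemma~\ref{choice}.

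For the second ones, $F(\cU_q)$ is $C^3$ in $\theta$. So the terms with $|m|>\ep^{-1/6}$ add up to $\lap h$. For the other terms we use the corrector
$$-\sum_{0<|m|\le\ep^{-1/6}}\frac{F_{e_j+m\cdot\nu}\,e^{i(e_j+m\cdot\nu)\cdot\theta}}{(\partial_t+u_j\partial_x)(m\cdot\sigma)} .$$
The denominators are $\gtrsim1/(h|m|)$ in modulus, since $|m_1+\sqrt2m_2|\gtrsim1/|m|$. In the tube of $Q$ the numerators vanish unless $j=Q$, by (G1) and (G2). So their derivatives along the rays of $j$ never involve the fine scale of $a_Q$. By Proposition~\ref{collision}(2) and the Cauchy--Schwarz inequality in $m$, the corrector is $\lap h$. Applying $L_\ep$ to it gives the terms in question, up to a transport error $\lap h$ and a dispersive error $\lap\ep h^{-1}\ep^{-1/6}$.
\end{proof}

\section{Proof of Proposition \ref{key}}
We look for a solution $u=U_q+W+w$, with $W=w=0$ at the initial time. The function $W$ collects the amplified errors and is attached to the beams. It will be a linear function of $w$, independent of $q$. Let $\kappa=0.26\,g$. For small $\delta$,
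\begin{equation}\label{kappa}
\kappa>\tfrac1\alpha-\tfrac14,
\end{equation}
with a gap independent of $\delta$. Let $I_k$ be the time interval from the beginning of the box $k$ to the beginning of the next box, or to $-\tau_{k_0}$. In the original variables we set
$$\|w\|_0=\sup_t|t|^\kappa\|w(t)\|_{L^2},\qquad\|w\|_1=\|w\|_0+\max_k\tau_k^\kappa\Lambda_k^{-N_5}\|w\|_{L^4(I_k;L^\infty)}.$$
The constants $N_1,\dots,N_5$ depend only on $\alpha$. They are chosen in this order, and before $\delta$.

A beam of the collision $k$ is called \emph{active} when it is outside its box and $\tau_k\Lambda_k^{-N_1}\le|t|\le\tau_k\Lambda_k^{N_1}$. It is \emph{inactive} when $|t|$ is outside this range. Since $\alpha>2$, we can fix $N_1$ so that
\begin{equation}\label{inactive}
\int_{\rm inactive}\|a_j(t)\|_{L^\infty}^\alpha dt\le\Lambda_k^{-1}.
\end{equation}
For an active beam of $U_0$ we write $w=e^{i\theta_j}J_j^{-1/2}\tilde w$ in the rescaled variables. We split the linearized term \eqref{VW} as
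\begin{equation}\label{split}
\big(V_1\tilde w+V_2\overline{(1-\Pi)\tilde w}\big)+V_2\overline{\Pi\tilde w},
\end{equation}
where $\Pi$ is as in Lemma~\ref{flight} with $R=\Lambda^{N_2}$. Let $\mathcal A_qw$ be the sum of the first parts of \eqref{split} over the active beams, and of $F'(U_q)w$ on the inactive beams and on the current collision.
\\
\\
\emph{Step One: the propagator of $i\partial_tw+\frac12\partial_x^2w=\mathcal A_qw$ from $t'$ to $t\ge t'$ has norm $|t'|^{o(1)}$ on $L^2$.}
\\
\\
We compute $\frac d{dt}\|w\|_{L^2}^2$. The real potentials $V_1$ do not contribute. By \eqref{sup}, $\|\mathcal A_qw\|_{L^1_tL^2_x}\lap\|w\|_{L^\infty_tL^2_x}$ on the active period of a beam. By Lemma~\ref{flight}(2), if $N_2$ is large, an active beam contributes at most $\Lambda_k^{-1}\sup_{[t',t]}\|w\|_{L^2}^2$. The sum of these terms is absorbed. For the rest we use the Gronwall lemma. By \eqref{inactive} the inactive beams cost a bounded factor, and each box costs a factor $E$. The product of these factors over the boxes after $t'$ is $\exp((\log\log|t'|)^{O(1)})$.
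\\
\\
\emph{Step Two: definition of $W$.}
\\
\\
Let $\chi_j$ be a cut-off equal to $1$ for $|y-y_j^0|\le C_1T$ and supported in $|y-y_j^0|\le2C_1T$. For $A$ we keep the cut-off that it had as the beam $B$ of the previous collision. Let $\tilde\chi_j$ be supported in the tube and equal to $1$ on the support of $\chi_j$. We set
$$W=\sum_{\rm beams}e^{i\theta_j}J_j^{-1/2}\chi_jz_j,$$
each term being written in its own units. Outside its box, $z_j$ solves the equation of Lemma~\ref{flight}(1) for the corresponding beam of $U_0$. The source is $f=V_2\overline{\Pi\tilde w}$ when the beam is active, and $f=0$ otherwise.

In the box we write the resonant part of $F'(\cU_0)[e^{i\theta_i}z]$ as $\sum_je^{i\theta_j}\cM_{ji}(t,x,\nu\cdot\theta)z$, with $\cM_{ji}$ real linear. We solve
\begin{equation}\label{zsys}
i\partial_tz_j+\ep\Delta_{J_j}z_j=\tilde\chi_j\cM_{jj}z_j+\sum_{i\ne j}(J_j/J_i)^{1/2}\cM_{ji}\chi_iz_i .
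\end{equation}
Every $z_j$ starts from zero, except that $z_A$ continues the previous $z_B$ (multiplied by the factor $e^{-icy}$ of Section~\ref{approx}). \emph{At the end of each box we reset $z_B$ to zero.}

For $i\ne j$, the coefficient $\cM_{ji}$ vanishes where $a_j=0$, unless we are in the central region and $j\neq P,Q,S$. Indeed, outside the central region (G1) provides in each block an absent beam different from $i,j$. A translation of $\theta_j$ can be compensated in $\nu\cdot\theta$ by these two angles, and then $F'(\cU_0)[e^{i\theta_i}z]$ does not change. For $j=P,Q,S$ no compensation is needed. In particular $\cM_{ji}$ is supported where $\chi_j=1$, and $z_B=0$ for $t\le-C_0T$.

The coefficients of \eqref{zsys} are $O(n^*)$, and their derivatives are $\lap h^{-1}\ll\ep^{-1/2}$. So the $H^1_\ep$ norm grows at most by a factor $E$ in the box. We combine this with Lemma~\ref{flight}(1). Because of the reset, the losses do not accumulate, and all the $z_j$ of the collision $k$ satisfy
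\begin{equation}\label{zbound}
\|z_j\|_\cZ\lap\ep^{0.26}\|w\|_0 .
\end{equation}
Away from the resets, $(i\partial_t+\frac12\partial_x^2)W$ equals $F'(U_0)W$, plus the second parts of \eqref{split}, plus an error. The error comes from $q_J$, from the commutators with $\chi_j$, and from the nonresonant terms. By \eqref{ray} and \eqref{linnr}, the collision $k$ contributes $\lap\ep^{0.27}\|w\|_0$ to it, in $\cN$ inside the box and in $L^1_tL^2_x$ outside.
\\
\\
\emph{Step Three: $z_B(T_*)$ is smooth up to a small remainder.}
\\
\\
Let $K=K_1^{10}=\Lambda^{N_3}$. Let $\mathsf P$ be the convolution with a smooth even probability density supported in $[-1/K,1/K]$, and let $\mathsf H=1-\mathsf P$. We claim that
\begin{equation}\label{clean}
\|\mathsf Hz_B(T_*)\|^2_{L^2}\lap K_1^{-1}\max_j\|z_j\|_\cZ^2,
\end{equation}
with a loss independent of $N_3$. We normalize the maximum to $1$.

The phase of $B$ is quadratic, so $\mathsf H$ commutes with $\Delta_{J_B}$. We compute $\frac d{dt}\|\mathsf Hz_B\|^2_{L^2}$ from \eqref{zsys}, and we expand the coefficients in Fourier series in $\varsigma$. They are $C^2$ in $\varsigma$, so the harmonics with $|m|>K_1$ contribute $\lap K_1^{-1}$. By (G2) and Proposition~\ref{collision}(2), the Fourier coefficients have Lipschitz constant $\lap1$ on the tube of $B$ for $t\ge-C_0T$. By \eqref{reson} we may replace $\nu\cdot\theta$ by $\sigma$ plus a constant.

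The term with $i=B$ and $m=0$ is at most $n^*\|\mathsf Hz_B\|_{L^2}^2$, plus a commutator $\lap K^{-1}$. It is handled by the Gronwall lemma. After integration in time, each of the other $O(K_1^2)$ terms has the form
$$\iint\mathsf c(t,x)\,e^{im\cdot\sigma}\,Z_1(t,y_i)\,(\mathsf HZ_2)(t,y_B)\,dxdt,\qquad\|Z_1\|_\cZ+\|Z_2\|_\cZ\lesssim1 .$$
Here $\mathsf c$ is a compactly supported Lipschitz function times the indicator of a time interval. We remove from $Z_1,Z_2$ the frequencies above $K_1\ep^{-1/2}$. This is done before expanding in $m$, and it costs $\lap K_1^{-1}$. Then $\|\partial_tZ_l\|_{L^2}\lesssim K_1$. By the fundamental theorem of calculus in $t$, at the price of a factor $n^*K_1^2$, we may assume that $Z_1,Z_2$ are independent of $t$ and bounded in $L^2$. There are three cases.
\begin{itemize}
\item If $i=B$ and $m\ne0$, we integrate by parts along the rays of $B$ and get $\lap hK_1$.
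\item If $i\ne B$, we take $(y_i,y_B)$ as variables. If moreover $m=0$ or $i=S$, the exponential is a function of $y_i$, and we absorb it in $Z_1$. We move $\mathsf H$ onto the kernel, whose $L^2$ norm becomes $\lap K^{-1/2}$.
\item If $i\ne B,S$ and $m\ne0$, we approximate the kernel by a trigonometric polynomial of degree $K$, with an $L^2$ error $\lap K^{-1/2}$. We have $\xi=(v_By_i-v_iy_B)/(v_B-v_i)+O(bn^*)$. So the mixed derivative of $m\cdot\sigma$ is nearly constant and $\gtrsim1/(hK_1)$ in modulus. By Lemma~\ref{hor} the polynomial contributes $\lap K^3h^{1/2}$.
\end{itemize}
For small $\delta$ the total is $\lap K_1^{-1}+K_1^4K^{-1/2}=2K_1^{-1}$, which proves \eqref{clean}.

Let $\vartheta_{B,q}$ be the function $\vartheta_B$ of $U_q$. We define
\begin{equation}\label{qhat}
\hat q_k=\mathsf P\big(e^{i\vartheta_{B,0}}\chi_Bz_B(T_*)\big),\qquad r_k=\chi_Bz_B(T_*)-e^{-i\vartheta_{B,0}}\hat q_k .
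\end{equation}
By \eqref{zbound} and \eqref{clean}, $\|r_k\|_{L^2}\le\Lambda^{C-N_3/20}\ep^{0.26}\|w\|_0$, where $C$ does not depend on $N_3$ or $N_4$. Also $\|\hat q_k\|_{W^{4,\infty}}\le\Lambda^{C+5N_3}\ep^{0.26}\|w\|_0$. We shall take $N_4=C+5N_3$.
\\
\\
\emph{Step Four: for every $q\in\mathcal K$ the equation for $w$ has a unique solution with $\|w\|_1\le1$.}
\\
\\
Away from the ends of the boxes, $U_q+W+w$ solves NLS if $(i\partial_t+\frac12\partial_x^2-\mathcal A_q)w$ equals the sum of the following terms:
\begin{itemize}
\item[(a)] $-\sum_k\mathcal R_k$, minus the error in Step Two;
\item[(b)] $F'(U_q)-F'(U_0)$ applied to $W$, and applied to $w$ on the active beams;
\item[(c)] $F(U_q+W+w)-F(U_q)-F'(U_q)[W+w]$.
\end{itemize}
We also impose on $w$, at the end of the box $k$, the jump
\begin{itemize}
\item[(d)] $e^{i\theta_B}J_B^{-1/2}\big(r_k+(e^{-i\vartheta_{B,0}}-e^{-i\vartheta_{B,q}})q_k\big)$.
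\end{itemize}
We solve this problem by the Duhamel formula with the propagator of Step One. Let $\|w\|_1\le1$.

Consider first the terms in (a), (b), (d) which belong to the collision $k$ and occur for $|t|\le\tau_k\Lambda_k^{N_1}$. By Lemma~\ref{residual}, \eqref{diff} and \eqref{zbound}, they are $\lap\ep^{0.27}$, with the exception of $r_k$. For a source in $\cN$ we first subtract its free Duhamel integral on the box, which by \eqref{sup} costs a factor $\lap1$. By Step One the contribution of all these terms is at most $\Lambda_k^{-1}|t|^{-\kappa}$ in $L^2$, provided $N_3$ is large and then $\delta$ is small. This is summable in $k$.

At earlier times only $\mathcal R_k$ is present. By Lemma~\ref{residual}, the $L^1_tL^2_x$ norms of these parts before the time $t$ add up to at most $|t|^{-g/3+C\delta}$.

The term (c) is $O(|U_q|^{\alpha-1}|W+w|^2+|W+w|^{\alpha+1})$. Since $\|z\|_{L^\infty}\lesssim\ep^{-1/4}\|z\|_{H^1_\ep}$, \eqref{zbound} shows that the norm of $W+w$ in $L^\infty(I_k;L^2)\cap L^4(I_k;L^\infty)$ is $\lap\tau_k^{-\kappa}$. By \eqref{sup} and the H\"older inequality,
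$$\|({\rm c})\|_{L^1(I_k;L^2)}\lap\tau_k^{-\kappa}\Big(\tau_k^{\frac1\alpha-\frac14-\kappa}+\tau_k^{\alpha(\frac1\alpha-\frac14-\kappa)}\Big).$$
By \eqref{kappa} we gain a fixed power of $\tau_k$.

So the image of $w$ is small for $\|\cdot\|_0$. The Strichartz estimate on $I_k$ and \eqref{sup} show that it is small for $\|\cdot\|_1$, if $N_5$ is large. The same estimates for differences show that we have a contraction on the unit ball.

The fixed point depends continuously on $q\in\mathcal K$ for the $C^1$ topology. Indeed $U_q$ is continuous in $q$ for the uniform norm, on a fixed compact set. The free Duhamel integral of $\sum\mathcal R_k$ is expressed through $U_q$ and $F(U_q)$, so it is continuous too.
\\
\\
\emph{Step Five: conclusion.}
\\
\\
By the choice of $N_4$, $q\mapsto\hat q$ is a continuous map of $\mathcal K$ into itself. By the Schauder theorem it has a fixed point. For this $q$, by \eqref{qhat} and (d), the jumps of $U_q$, $W$ and $w$ cancel. Hence $u=U_q+W+w\in\mathcal C_tL^2_x\cap L^4_tL^\infty_x$ solves NLS.

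At the initial time $u=U_q\in H^1$. By uniqueness in the above class, $u$ is a global $H^1$ solution. Its mass is $1+O(1/k_0)$. Its energy is small, by \eqref{sup} and because the beams of the collision $k$ have $\dot H^1$ norm at most $n^*\mathsf V_k$. So $\sup_t\|u(t)\|_{H^1}\le2$.

Finally $\|u(t)-U_q(t)\|_{L^2}\le|t|^{-\kappa+C\delta}$. By \eqref{where} and \eqref{diff}, the mass of $u(t)$ in $|x|>|t|^\beta$ is $O(1/k_0)$ for $-\tau_{k_1}\le t\le-\tau_{k_0}$. We conclude by taking $k_0$ large, $\tau=\tau_{k_0}$ and $\tau_{k_1}>\tau'$.
\hfill$\Box$

\section{Proof of Theorems \ref{main} and \ref{threshold}}
\begin{proof}[Proof of Theorem \ref{main}]
We apply Proposition~\ref{key} with $\eta_0/2$ in place of $\eta_0$ and with $\tau'\to\infty$. The solutions are bounded in $L^\infty_tH^1_x$, and their time derivatives are bounded in $L^\infty_tH^{-1}_x$. So a subsequence converges locally uniformly on $\R\times\R$ to a solution $u_\infty\in L^\infty_tH^1_x$. In dimension one such a solution is determined by its datum, hence $u_\infty\in\mathcal C(\R;H^1)$. Its mass is at most $1+\eta_0/2$. Its mass in $|x|\le|t|^\beta$ is at least $1-\eta_0/2$ for every $t\le-\tau$.

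We set $u(t,x)=\lambda^{2/\alpha}\overline{u_\infty(-\lambda^2t,\lambda x)}$. Since $\alpha<4$, $\|u(0)\|_{H^1}\to0$ as $\lambda\to0$. Since $\beta>1/2$, we have $\lambda^{-1}(\lambda^2t)^\beta\le t^\beta$ for $\lambda\le1$, and \eqref{loc} follows. The last claim follows because $\|e^{it\partial_x^2/2}f_+\|_{L^2(|x|\le t^\beta)}\to0$. This is a consequence of the dispersive estimate for $f_+\in L^1\cap L^2$, and it extends to $L^2$ by density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}]
For $\alpha>4$ all $H^1$ solutions scatter in $H^1$, by \cite{Na} on $\R$ and by \cite{TV} on $\R\times\T$. For $\alpha=4$ the same holds by \cite{Do} and persistence of regularity on $\R$, and by \cite{CGZ} on $\R\times\T$. So (3) implies (1), and clearly (1) implies (2).

On $\R$, (2) fails for $2<\alpha<4$ by Theorem~\ref{main}. It fails for $0<\alpha\le2$ because in this range no solution with a nonzero datum in $C_0^\infty$ scatters in $L^2$ (see \cite{Ba}, \cite{Caz}). These solutions, extended independently of the periodic variable, are small solutions on $\R\times\T$. If one of them scattered there, then by averaging over $\T$ it would scatter on $\R$.
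\end{proof}

\end{document}
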